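\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title[Hanlon's Conjectures]{Hanlon's Conjectures on Truncated Heisenberg Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 17B56, 05E10, Secondary 17B30, 14F10}
\keywords{Heisenberg algebra, Property M, Laplacian, exotic nilpotent cone}

\begin{abstract}
We find the whole spectrum of the Laplacian of $\cH_3\otimes\C[t]/(t^n)$, where $\cH_3$ is the three-dimensional Heisenberg Lie algebra. This proves Hanlon's eigenvalue conjecture, and his Property M conjecture for $\cH_3$. The operators in the proof are constructed from exponentials, in a way that resembles a method that Kur\c{s}ung\"oz introduced for partition identities. With an additional geometric input, the same deformation gives Property M for Heisenberg algebras of every dimension.
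\end{abstract}

\maketitle

\section{Introduction}

In his work on Macdonald's constant term identities, Hanlon \cite{H86,H90} asked when the homology of a truncated current algebra is as small as it can be. A complex Lie algebra $\mathfrak g$ has \emph{Property M} if, for all $n\ge1$,
\[
 H_*\big(\mathfrak g\otimes\C[t]/(t^n)\big)\cong H_*(\mathfrak g)^{\otimes n}
\]
as graded vector spaces. For semisimple $\mathfrak g$ this is part of the strong Macdonald conjecture, proved by Fishel, Grojnowski and Teleman \cite{FGT}. Hanlon also expected it for certain nilpotent algebras. Kumar \cite{Kum} showed that it can fail for nilradicals of parabolic subalgebras. The following case was left open.

\begin{conjecture}[Hanlon]\label{conjM}
The Heisenberg Lie algebras $\cH_{2r+1}$ have Property M.
\end{conjecture}

For $\cH_3$, Hanlon proposed to study the Laplacian $L$ of the standard complex. It acts on spaces $\Lambda^{a,b,c}$, defined in section \ref{secPrelim}. Let $\mu_n(a,b,c;j)$ be the multiplicity of $j$ as an eigenvalue on $\Lambda^{a,b,c}$.

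\begin{conjecture}[Hanlon \cite{H90}, see also \cite{AA}]\label{conjE}
The eigenvalues of $L$ on $\Lambda^{a,b,0}$ are non-negative integers, and
\[
 \sum_{a,b,j}\mu_n(a,b,0;j)\,x^ay^b\lambda^j=\prod_{i=1}^n(1+x+y+\lambda^ixy).
\]
\end{conjecture}

Adin and Athanasiadis \cite{AA} proved special cases of Conjecture \ref{conjE}. The best result on Conjecture \ref{conjM} that we know concerns two of the $n+1$ values of $c$.

\begin{theorem}[Hanlon and Wachs \cite{HW}]\label{thHW}
The components $c=0$ and $c=n$ of the homology of $\cH_3\otimes\C[t]/(t^n)$ both have dimension $3^n$.
\end{theorem}

We prove both conjectures in full, and we determine the spectrum for every $c$.

Our construction has a parallel in partition theory. Building on work of Andrews, Kur\c{s}ung\"oz \cite{Kur} solves the functional equations behind Rogers-Ramanujan-Gordon type identities by construction. He assumes that the unknowns depend on their index $a$ only through exponentials such as $(q^{-i})^a$, with coefficients free of $a$. The index then drops out, finite linear systems remain, and the boundary conditions determine the coefficients. We expand the generators of the complex in similar exponentials, with the exponent of $t$ as the index. The resulting operator has the spectrum of $L$ for every $q$, and it becomes triangular as $q\to0$.

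Two borrowed ideas should be named. Comparing $t^n$ with a polynomial with distinct roots is the usual motivation for Property M. Reading off a spectrum in an asymptotic region is standard for Calogero-Sutherland operators.

For $r\ge2$ the spectrum need not be integral, and the explicit solution is not available. There we keep the deformation, and control it by Kato's exotic Springer correspondence \cite{Ka} and a Fourier transform argument modelled on \cite{HK}.

Section \ref{secPrelim} fixes notation and states the results we quote. The proofs are in section \ref{secMain}. Section \ref{secConstruction} explains how the operators used there are found, and section \ref{secFuture} lists some questions.

\section{Preliminaries}\label{secPrelim}

The algebra $\cH_{2r+1}$ is $V\oplus\C z$, where $(V,\omega)$ is a symplectic space of dimension $2r$, $z$ is central, and $[v,v']=\omega(v,v')z$. For $r=1$ choose a basis $e,f$ of $V$ with $[e,f]=z$. Write $e_u,f_u,z_u$ for the products of $e,f,z$ with $t^u$, where $0\le u<n$. Let $\Lambda$ be the exterior algebra on these $3n$ elements, with the monomials as an orthonormal basis. The subspace $\Lambda^{a,b,c}$ is spanned by the monomials with $a$ factors $e_u$, $b$ factors $f_u$ and $c$ factors $z_u$.

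Let $a_u$ and $b_u$ be exterior multiplication by $e_u$ and $f_u$, and let $c_u$ be \emph{contraction} with $z_{n-1-u}$. Stars denote adjoints, and $\{X,Y\}=XY+YX$. Then
\[
 \{a_u^*,a_v\}=\{b_u^*,b_v\}=\{c_u^*,c_v\}=\delta_{uv},
\]
and all other pairs anticommute. Up to an overall sign, the boundary map and its adjoint are
\begin{equation}\label{eqBoundary}
 \partial=\sum_{u+v+w=n-1}c_w^*b_v^*a_u^*,\qquad
 \partial^*=\sum_{u+v+w=n-1}a_ub_vc_w .
\end{equation}
The Laplacian $L=\{\partial,\partial^*\}$ is self-adjoint and preserves each $\Lambda^{a,b,c}$. Its kernel is isomorphic to the homology.

The vector $\Omega=z_0\wedge\dots\wedge z_{n-1}$ is killed by all starred operators. The monomials in the $a_u,b_u,c_u$, applied to $\Omega$, form a basis of $\Lambda$. The \emph{degree} of such a basis vector is the sum of the subscripts in the monomial.

We write $\Phi[y_1,y_2,y_3]$ for the second divided difference of a polynomial $\Phi$. For $\Phi=t^{m+2}$ it equals
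\[
 h_m(y_1,y_2,y_3)=\sum_{u+v+w=m}y_1^uy_2^vy_3^w .
\]

The rest of this section is needed only for Theorem \ref{thAll}. Let $R$ be the space of polynomials of degree less than $n$, and let $F=R^*$. Give $E=F\oplus R$ the symplectic form
\[
 \langle(\phi,g),(\phi',g')\rangle=\phi(g')-\phi'(g),
\]
and put $G=Sp(E)$. A symmetric form $\sigma\in S^2F$ is a map $R\to F$. Extended by zero on $F$, it is an element of the Lie algebra of $G$.

\begin{theorem}[Howe \cite{Ho}]\label{thHowe}
The space $\Lambda(V^*\otimes F)$ is a representation of $G$ in which $\sigma\in S^2F$ acts as exterior multiplication by $\omega\otimes\sigma\in\Lambda^2(V^*\otimes F)$.
\end{theorem}

Put
\[
 \mathfrak p=\{X\in\operatorname{End}E:\langle Xv,v\rangle=0\text{ for all }v\},\qquad \V=\mathfrak p\times E .
\]
The pairing $\operatorname{tr}(XX')+\langle v,v'\rangle$ identifies $\V$ with its dual. Let $\A^n$ be the space of monic polynomials of degree $n$. Let $O$ be its coordinate ring, and let $\fm\subset O$ be the ideal of the point $t^n$. The Pfaffian gives a $G$-invariant map $\chi:\V\to\A^n$ with $\chi(X,v)^2=\det(t-X)$. The \emph{exotic nilpotent cone} is $\cN=\chi^{-1}(t^n)$.

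Fix a Borel subgroup $B\subset G$ and a maximal torus in it. Let $\V^{>0}$ and $\V^{\ge0}$ be the sums of the positive and of the non-negative weight spaces of $\V$. We have proper maps
\[
 \nu:\widetilde\cN=G\times_B\V^{>0}\to\V,\qquad
 \pi:\widetilde\V=G\times_B\V^{\ge0}\to\V .
\]
The zero weight space consists of the diagonal elements of $\mathfrak p$ and has dimension $n$. Hence $\pi^{-1}(\cN)=\widetilde\cN$ as sets, and $\widetilde\cN$ is smooth of codimension $n$ in $\widetilde\V$.

\begin{theorem}[Kato \cite{Ka}]\label{thKato}
The group $G$ has finitely many orbits on $\cN$, all with connected stabilizers. The map $\nu$ is a semismall resolution of $\cN$. The intersection cohomology complex of every orbit closure is a direct summand of $R\nu_*\C[\dim\cN]$.
\end{theorem}

Kato omits the scalars from $\mathfrak p$, which changes neither $\cN$ nor $\widetilde\cN$. We use his theorem in the language of $\mathcal D$-modules \cite{HTT}. It says that $\nu_+\cO_{\widetilde\cN}$ is concentrated in degree zero, and that every simple $G$-equivariant $\mathcal D_\V$-module supported on $\cN$ is a direct summand of it.

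The Fourier transform of the direct image of a subbundle of $G/B\times\V$ is the direct image of the orthogonal subbundle \cite{Br,HK}. Since $\V^{\ge0}=(\V^{>0})^\perp$, the Fourier transform of $\nu_+\cO_{\widetilde\cN}$ is
\begin{equation}\label{eqSpringer}
 \mathcal S=\pi_+\cO_{\widetilde\V}.
\end{equation}

\section{Main Results}\label{secMain}

We prove the following two theorems.

\begin{theorem}\label{thSpectrum}
For every $n\ge1$, all eigenvalues of $L$ are non-negative integers, and
\[
 \sum_{a,b,c,j}\mu_n(a,b,c;j)\,x^ay^bs^c\lambda^j
 =\prod_{i=1}^n\Big(1+x+y+s(x+y+xy)+\lambda^i(xy+s)\Big).
\]
\end{theorem}

\begin{theorem}\label{thAll}
For all $r,n\ge1$ and every monic polynomial $P$ of degree $n$,
\[
 H_*\big(\cH_{2r+1}\otimes\C[t]/(P)\big)\cong H_*(\cH_{2r+1})^{\otimes n}
\]
as graded $Sp(V)$-modules.
\end{theorem}

The case $s=0$ of Theorem \ref{thSpectrum} is Conjecture \ref{conjE}. The case $\lambda=0$, $x=y=s$ gives the Poincar\'e polynomial $(1+2y+2y^2+y^3)^n$, which is Conjecture \ref{conjM} for $\cH_3$. Theorem \ref{thHW} is read off from the coefficients of $s^0$ and $s^n$ at $\lambda=0$.

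The case $P=t^n$ of Theorem \ref{thAll} is Conjecture \ref{conjM} in general. By Santharoubane's formula \cite{Sa} for $n=1$, the Poincar\'e polynomial is
\[
 \left(\sum_{j=0}^r\left[\binom{2r}{j}-\binom{2r}{j-2}\right](y^j+y^{2r+1-j})\right)^n .
\]

For the first theorem we need two auxiliary operators. Let $0<q<1$, and put
\[
 \zeta_i=q^{-i}\quad(1\le i\le n),\qquad P(t)=\prod_{i=1}^n(t-\zeta_i).
\]
For $m\ge0$, let $\eta(m)$ be the coefficient of $t^{m+1}$ in $P$, and let
\[
 \theta(m)=\sum_{i=1}^n\frac{\zeta_i^m}{P'(\zeta_i)} .
\]
Define
\[
 D=\sum_{0\le u,v,w<n}\theta(u+v+w)\,c_w^*b_v^*a_u^*,\qquad
 H=\sum_{0\le u,v,w<n}\eta(u+v+w)\,a_ub_vc_w ,
\]
and $L_q=\{D,H\}$. This operator preserves each $\Lambda^{a,b,c}$.

\begin{lemma}\label{lmSame}
The operators $L_q$ and $L$ have the same characteristic polynomial on each $\Lambda^{a,b,c}$.
\end{lemma}

\begin{proof}
By Lagrange interpolation, and because $P$ is monic of degree $n$,
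\begin{equation}\label{eqBC}
\begin{gathered}
 \theta(n-1)=\eta(n-1)=1,\\
 \theta(m)=0\ \text{ for }m<n-1,\qquad \eta(m)=0\ \text{ for }m>n-1 .
\end{gathered}
\end{equation}
Compare with \eqref{eqBoundary}. The operator $\partial$ lowers the degree by $n-1$, and each term of $D-\partial$ lowers it by more. The operator $\partial^*$ raises the degree by $n-1$, and each term of $H-\partial^*$ raises it by less. So $L$ preserves the degree and $L_q-L$ strictly lowers it. Hence $L_q$ is block triangular, with the same diagonal blocks as $L$.
\end{proof}

Now we pass to exponentials. Since the $\zeta_i$ are distinct, there are unique operators $A_i,B_i,C_i$, independent of $u$, such that
\begin{equation}\label{eqAnsatz}
 a_u=\sum_{i=1}^nA_i\,(q^{-i})^u,\qquad
 b_u=\sum_{i=1}^nB_i\,(q^{-i})^u,\qquad
 c_u=\sum_{i=1}^nC_i\,(q^{-i})^u
\end{equation}
for $0\le u<n$. Put $\bar A_i=\sum_u\zeta_i^ua_u^*$, and define $\bar B_i,\bar C_i$ likewise. From $\{\bar A_i,a_u\}=\zeta_i^u$ we get $\{\bar A_i,A_l\}=\delta_{il}$. The same holds for $B$ and $C$, and all other pairs anticommute. The barred operators kill $\Omega$. They are not the adjoints of the unbarred ones, but this will not matter.

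The monomials in the $A_i,B_i,C_i$, with factors in a fixed order, give a second basis of $\Lambda$ when applied to $\Omega$. It is indexed by \emph{configurations} $S=(S_1,\dots,S_n)$ with $S_i\subseteq\{A,B,C\}$. We call $i$ a \emph{site}, and the elements of $S_i$ its \emph{particles}. Each basis vector lies in one of the spaces $\Lambda^{a,b,c}$. In this basis the matrices of $A_i,\bar A_i$, etc.\ do not depend on $q$.

Let $\Pi_i$ be the projection onto the configurations with $|S_i|\in\{0,3\}$. For $i\ne l$, put
\[
 U_{il}=\sum_{\rm cyc}\bar C_i\,(1-A_i\bar A_i-B_i\bar B_i)\,C_l,\qquad
 W_{il}=\sum_{\rm cyc}A_iB_i\bar B_l\bar A_l ,
\]
where the sums run over the three cyclic rotations of the letters $A,B,C$. Finally, put
\[
 \beta_{il}=\frac{\zeta_i}{\zeta_i-\zeta_l}=\frac1{1-q^{i-l}},\qquad
 \alpha_i=1+\sum_{l\ne i}\beta_{il}.
\]

\begin{lemma}\label{lmSites}
We have
\[
 L_q=\sum_i\alpha_i\Pi_i+\sum_{i\ne l}\beta_{il}
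 \left(U_{il}+\frac{P'(\zeta_i)}{P'(\zeta_l)}\,W_{il}\right).
\]
\end{lemma}

\begin{proof}
By the definition of $\theta$,
\[
 D=\sum_m\frac{D_m}{P'(\zeta_m)},\qquad D_m=\bar C_m\bar B_m\bar A_m .
\]
Insert \eqref{eqAnsatz} in $H$. Since $\eta(m)=0$ for $m\ge n$, the restriction $u,v,w<n$ is automatic. So the coefficient of $A_iB_jC_l$ is
\[
 \sum_m\eta(m)h_m(\zeta_i,\zeta_j,\zeta_l)=\Phi[\zeta_i,\zeta_j,\zeta_l],\qquad \Phi(t)=tP(t).
\]
The polynomial $\Phi$ vanishes at every $\zeta_i$. Hence this coefficient is zero when $i,j,l$ are distinct. For $i\ne l$,
\begin{align*}
 \Phi[\zeta_i,\zeta_i,\zeta_l]&=\frac{\Phi'(\zeta_i)}{\zeta_i-\zeta_l}=\beta_{il}P'(\zeta_i),\\
 \Phi[\zeta_i,\zeta_i,\zeta_i]&=P'(\zeta_i)+\tfrac12\zeta_iP''(\zeta_i)=\alpha_iP'(\zeta_i).
\end{align*}
A cyclic rotation of three anticommuting factors causes no sign, so
\[
 H=\sum_iP'(\zeta_i)\Big(\alpha_iA_iB_iC_i+\sum_{l\ne i}\beta_{il}\sum_{\rm cyc}A_iB_iC_l\Big).
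\]
The operator $D_m$ is invariant under rotation of the letters. It anticommutes with every term of $H$ that does not involve the site $m$. The remaining anticommutators are, up to rotation,
\begin{align*}
 \{D_i,A_iB_iC_i\}&=\Pi_i,\\
 \{D_l,A_iB_iC_l\}&=A_iB_i\bar B_l\bar A_l,\\
 \{D_i,A_iB_iC_l\}&=\bar C_i\big(\bar B_i\bar A_iA_iB_i-A_iB_i\bar B_i\bar A_i\big)C_l\\
 &=\bar C_i(1-A_i\bar A_i-B_i\bar B_i)C_l .
\end{align*}
Adding them with their coefficients gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thSpectrum}]
Fix $a,b,c$ and work on $\Lambda^{a,b,c}$. Call a site \emph{heavy} if it has at least two particles, and \emph{light} otherwise.

The operator $W_{il}$ moves two particles from $l$ to $i$. Whenever it acts nontrivially, $l$ changes from heavy to light and $i$ changes from light to heavy.

The operator $U_{il}$ moves one particle from $i$ to $l$, with the factor $\pm(2-|S_i|)$. So it acts only when $|S_i|$ is $1$ or $3$, and the site $i$ keeps its status. The site $l$ also keeps its status, unless $|S_l|=1$, in which case it becomes heavy.

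Therefore $L_q$ never decreases the number of heavy sites. Deleting the matrix entries that increase this number does not change the characteristic polynomial. This replaces $U_{il}$ by an operator $U'_{il}$ that preserves the set of heavy sites.

Next, conjugate by the diagonal matrix with entries
\[
 g(S)=\prod_{i\text{ heavy}}P'(\zeta_i),
\]
so that the entry from $S$ to $S'$ is multiplied by $g(S)/g(S')$. This fixes $\Pi_i$ and $U'_{il}$, and multiplies $W_{il}$ by $P'(\zeta_l)/P'(\zeta_i)$. By Lemmas \ref{lmSame} and \ref{lmSites}, $L$ has the same characteristic polynomial as the matrix
\[
 \sum_i\alpha_i\Pi_i+\sum_{i\ne l}\beta_{il}(U'_{il}+W_{il})
\]
for every $q\in(0,1)$. Only the scalars $\alpha_i$ and $\beta_{il}$ depend on $q$. As $q\to0$, $\beta_{il}$ tends to $1$ if $l<i$ and to $0$ if $l>i$. So $\alpha_i$ tends to $i$. By continuity, $L$ has the same characteristic polynomial as
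\begin{equation}\label{eqLimit}
 \sum_i i\,\Pi_i+\sum_{l<i}(U'_{il}+W_{il}).
\end{equation}

For $l<i$, the operator $W_{il}$ increases the sum of the indices of the heavy sites. The operator $U'_{il}$ preserves this sum and decreases $\sum_jj|S_j|$. Thus \eqref{eqLimit} is triangular for a suitable ordering of the configurations. Its diagonal entry at $S$ is the sum of those $i$ for which $|S_i|\in\{0,3\}$.

It remains to count. A particle $A$ contributes $x$ and a particle $B$ contributes $y$. A site contributes $s$ when it does \emph{not} contain $C$, because the operators $c_u$ remove the $z$'s from $\Omega$. The empty and the full site $i$ together give $\lambda^i(s+xy)$. The other six subsets give $1+x+y+s(x+y+xy)$. The product over $i$ is the stated formula.
\end{proof}

We turn to Theorem \ref{thAll}, and now let $P$ be any point of $\A^n$. Identify $\C[t]/(P)$ with $R$. For $\phi\in F$ define $\sigma_{\phi,P}\in S^2F$ by
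\[
 \sigma_{\phi,P}(g,h)=\phi(gh\bmod P).
\]
This is linear and injective in $\phi$, and polynomial in $P$. So for each $P$, the abelian Lie algebra $F$ acts on any finite-dimensional representation $U$ of $G$. The cochain complexes of these actions form one complex
\[
 K(U)=O\otimes U\otimes\Lambda^\bullet F^*
\]
of finitely generated free $O$-modules. Let $M^j(U)$ be its $j$th cohomology. Let $Y\subset\V$ be the open set of pairs $(X,v)$ for which $v,Xv,\dots,X^{n-1}v$ are linearly independent.

\begin{lemma}\label{lmY}
There is an $O$-linear and $G$-equivariant isomorphism
\[
 H^j(Y,\cO_Y)\cong\bigoplus_UU^*\otimes M^j(U),
\]
where $U$ runs over the irreducible representations of $G$, and $O$ acts on the left side through $\chi$.
\end{lemma}

\begin{proof}
Let $X_P\in\mathfrak p$ act on $R$ as multiplication by $t$ modulo $P$, and on $F$ as the transpose $t^*$ of this map. Let $\tau\in F$ take the coefficient of $t^{n-1}$. The vectors $(t^*)^i\tau$ with $0\le i<n$ form a basis of $F$. So we have a map
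\[
 \rho:G\times\A^n\to Y,\qquad \rho(g,P)=g\cdot(X_P,\tau),
\]
and $\chi(\rho(g,P))=P$.

Conjugation by $\exp\sigma$, where $\sigma\in S^2F$, adds $\sigma t-t^*\sigma\in\Lambda^2F$ to $X_P$. This vanishes exactly when $\sigma(tg,h)=\sigma(g,th)$ for all $g,h$, that is, when $\sigma=\sigma_{\phi,P}$ for some $\phi$. The linear map $\sigma\mapsto\sigma t-t^*\sigma$ from $S^2F$ to $\Lambda^2F$ thus has a kernel of dimension $n$. By counting dimensions, it is onto.

Let $(X,v)\in Y$ and $P=\chi(X,v)$. We have $\langle X^iv,X^jv\rangle=0$ for all $i,j$. So the $X^iv$ span an $X$-stable Lagrangian subspace, on which $X$ has characteristic polynomial $P$. After applying an element of $G$, we may assume that $X^iv=(t^*)^i\tau$ for all $i$. Then $X-X_P\in\Lambda^2F$, and a suitable $\exp\sigma$ removes this difference while fixing $\tau$. So $\rho$ is onto.

An element of $G$ that fixes $(X_P,\tau)$ fixes $F$ pointwise. It is therefore of the form $\exp\sigma$, and then $\sigma=\sigma_{\phi,P}$. Hence the fibres of $\rho$ are the orbits of the free action
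\[
 (g,P)\cdot\phi=(g\exp\sigma_{\phi,P},\,P)
\]
of the vector group $F$. The kernel of $d\rho$ at any point is tangent to a slice $G\times\{P\}$, and is the Lie algebra of a stabilizer. So it has dimension $n$. Since $\dim G=2n^2+n=\dim Y$, the map $\rho$ is smooth. It is thus a principal $F$-bundle.

Such a bundle is locally trivial, so its relative de Rham complex resolves $\cO_Y$. Since $G\times\A^n$ is affine, $H^j(Y,\cO_Y)$ is the $j$th cohomology of the complex of global sections,
\[
 O\otimes\C[G]\otimes\Lambda^\bullet F^* .
\]
Here $F$ acts by right translation. The decomposition $\C[G]=\bigoplus U^*\otimes U$ finishes the proof.
\end{proof}

\begin{lemma}\label{lmFree}
Every $M^j(U)$ is a free $O$-module.
\end{lemma}

\begin{proof}
We may assume that $U$ is irreducible. Put $\mathcal M=H^j(Y,\cO_Y)$. This is the module of global sections of the $j$th direct image of $\cO_Y$ under the open embedding $Y\subset\V$. So it is a holonomic $G$-equivariant $\mathcal D_\V$-module. In particular it has finite length.

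Scaling $X$ preserves $Y$ and commutes with $G$. It gives a grading of $\mathcal M$, in which the coefficients of $\chi$ have degrees $1,\dots,n$. By Lemma \ref{lmY}, each isotypic component of $\mathcal M$ is a finitely generated graded $O$-module. Its degrees are therefore bounded below.

Under $\V\cong\V^*$, the non-leading coefficients of $\chi$ become $G$-invariant differential operators with constant coefficients. They preserve the isotypic components and lower the degree, so they act locally nilpotently on $\mathcal M$. This says that the inverse Fourier transform of $\mathcal M$ is supported on $\cN$. That transform is again holonomic and equivariant. By Theorem \ref{thKato} and \eqref{eqSpringer}, every composition factor of $\mathcal M$ is a direct summand of $\mathcal S$.

We compute the local cohomology of $\mathcal S$ along $\cN$. Local cohomology commutes with direct images, by base change to the complement of $\cN$ \cite[\S1.7]{HTT}. Since $\pi^{-1}(\cN)=\widetilde\cN$ is smooth of codimension $n$,
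\[
 R\Gamma_\cN\mathcal S\cong\pi_+R\Gamma_{\widetilde\cN}\cO_{\widetilde\V}\cong\nu_+\cO_{\widetilde\cN}[-n].
\]
By Theorem \ref{thKato}, this is concentrated in degree $n$. As $\V$ is affine and $\fm$ cuts out $\cN$, we get $H^i_\fm(\mathcal S)=0$ for $i<n$.

The same vanishing holds for the direct summands of $\mathcal S$. By the long exact sequence it holds for $\mathcal M$, and then for its $O$-module summand $M^j(U)$. A finitely generated graded module with this property over a polynomial ring in $n$ variables is free, by the Auslander-Buchsbaum formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thAll}]
By duality it is enough to treat cohomology. The cochain complex of $\cH_{2r+1}\otimes\C[t]/(P)$ is
\[
 \Lambda(V^*\otimes F)\otimes\Lambda F,\qquad d\phi=\omega\otimes\sigma_{\phi,P}\quad(\phi\in F),
\]
up to a constant factor in $d$. Put $U=\Lambda(V^*\otimes F)$. By Theorem \ref{thHowe}, this complex is the Koszul complex of the commuting operators $\sigma_{\phi,P}$ on $U$. Koszul complexes are self-dual, so up to regrading it is the fibre of $K(U)$ at $P$.

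By Lemma \ref{lmFree}, $K(U)$ is a bounded complex of free modules with free cohomology. Such a complex splits. So the total dimension of the cohomology of its fibre does not depend on $P$.

The differential $d$ is polynomial in $P$ and commutes with $Sp(V)$. Hence the multiplicity of a given irreducible $Sp(V)$-module in a given cohomological degree is upper semicontinuous in $P$. A sum of these multiplicities with positive weights is constant, so each of them is constant.

When $P$ has distinct roots, $\C[t]/(P)\cong\C^n$, and the Lie algebra is the direct sum of $n$ copies of $\cH_{2r+1}$. The K\"unneth formula gives the theorem for such $P$, and hence for all $P$.
\end{proof}

\section{Construction of the Operators}\label{secConstruction}

The sequences $\theta$ and $\eta$ were given in section \ref{secMain} without motivation. We now derive them by an ansatz resembling that of \cite{Kur}. Assume that $n\ge2$.

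The proof of Lemma \ref{lmSame} uses nothing about the two sequences except \eqref{eqBC}. We regard these equations as boundary conditions, and the other values as unknowns. We substitute the exponentials \eqref{eqAnsatz}, and ask that each term of $D$ and $H$ involve as few sites as possible.

For $D$, terms with one site suffice. The equation $D=\sum_i\kappa_i\bar C_i\bar B_i\bar A_i$ means that
\[
 \theta(m)=\sum_i\kappa_i\,(q^{-i})^m,
\]
with $\kappa_i$ free of $m$. The boundary conditions are a Vandermonde system for the $\kappa_i$. Its only solution is $\kappa_i=1/P'(\zeta_i)$.

For $H$, put $\Phi(t)=\sum_m\eta(m)t^{m+2}+\ell(t)$, where the linear polynomial $\ell$ is chosen so that $\Phi(\zeta_1)=\Phi(\zeta_2)=0$. The boundary conditions say that $\Phi$ is monic of degree $n+1$. The coefficient of $A_iB_jC_l$ in $H$ is $\Phi[\zeta_i,\zeta_j,\zeta_l]$.

If only terms with one site were present, every $\zeta_i$ would be a double root of $\Phi$. This is impossible, because $2n>n+1$. So we admit a second family of terms, with two sites, and exclude only those with three. The equations
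\[
 \Phi[\zeta_i,\zeta_j,\zeta_l]=0\qquad(i,j,l\text{ distinct})
\]
hold exactly when $\Phi$ vanishes at all the $\zeta_i$. Their general solution is $\Phi=(t-\gamma)P(t)$. It gives
\[
 \beta_{il}=\frac{\zeta_i-\gamma}{\zeta_i-\zeta_l},\qquad \alpha_i=1+\sum_{l\ne i}\beta_{il}.
\]
The choice $\gamma=0$ makes these coefficients depend only on the ratios $q^{i-l}$. The two values $0$ and $1$ of $\lim_{q\to0}\beta_{il}$ then produce both the triangular form \eqref{eqLimit} and the eigenvalues $1,\dots,n$.

Integrality is special to dimension three. Take $\cH_5$ with $[e^i,f^j]=\delta_{ij}z$, take $n=2$, and again declare the monomials orthonormal. Put
\[
 E_0=\sum_{i=1}^2e_0^i\wedge f_0^i,\quad
 E_1=\sum_{i=1}^2(e_0^i\wedge f_1^i+e_1^i\wedge f_0^i),\quad
 E_2=\sum_{i=1}^2e_1^i\wedge f_1^i .
\]
On monomials without $z$'s the Laplacian is $E_0E_0^*+E_1E_1^*$, where $E_j$ acts by exterior multiplication. It sends $E_0E_2$ to $2E_0E_2-E_1^2$, and $E_1^2$ to $6E_1^2-2E_0E_2$. So $4\pm\sqrt6$ are eigenvalues. This is why Theorem \ref{thAll} needed a different tool.

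\section{Future Research}\label{secFuture}

The Laplacian also preserves the total exponent of $t$. The deformation $L_q$ does not, so Theorem \ref{thSpectrum} says nothing about this grading. The joint distribution of the eigenvalue and the exponent of $t$ would give a $q$-analogue of the product formula. Its constant term in $\lambda$ would be the fully graded Poincar\'e series of the homology.

It would be good to have an elementary proof of Theorem \ref{thAll}. The example in section \ref{secConstruction} does not exclude one, since the adjoint of $\partial$ may be replaced by another homotopy. Can a suitable homotopy, perhaps with terms of higher order, be constructed from exponentials?

Finally, $\cH_{2r+1}$ is the nilradical of a parabolic subalgebra of $\mathfrak{sl}_{r+2}$. In view of \cite{Kum} and Theorem \ref{thAll}, some non-abelian nilradicals have Property M and some do not. We do not know a criterion that separates them.

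\begin{thebibliography}{99}

\bibitem{AA} R. M. Adin and C. A. Athanasiadis, \emph{On Hanlon's eigenvalue conjecture}, J. Combin. Theory Ser. A \textbf{73} (1996).

\bibitem{Br} J.-L. Brylinski, \emph{Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques}, Ast\'erisque \textbf{140--141} (1986), 3--134.

\bibitem{FGT} S. Fishel, I. Grojnowski and C. Teleman, \emph{The strong Macdonald conjecture and Hodge theory on the loop Grassmannian}, Ann. of Math. \textbf{168} (2008), 175--220.

\bibitem{H86} P. Hanlon, \emph{Cyclic homology and the Macdonald conjectures}, Invent. Math. \textbf{86} (1986), 131--159.

\bibitem{H90} P. Hanlon, \emph{Some conjectures and results concerning the homology of nilpotent Lie algebras}, Adv. Math. \textbf{84} (1990), 91--134.

\bibitem{HW} P. Hanlon and M. L. Wachs, \emph{On the Property M conjecture for the Heisenberg Lie algebra}, J. Combin. Theory Ser. A \textbf{99} (2002), 219--231.

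\bibitem{HK} R. Hotta and M. Kashiwara, \emph{The invariant holonomic system on a semisimple Lie algebra}, Invent. Math. \textbf{75} (1984), 327--358.

\bibitem{HTT} R. Hotta, K. Takeuchi and T. Tanisaki, \emph{D-Modules, Perverse Sheaves, and Representation Theory}, Birkh\"auser, 2008.

\bibitem{Ho} R. Howe, \emph{Remarks on classical invariant theory}, Trans. Amer. Math. Soc. \textbf{313} (1989), 539--570.

\bibitem{Ka} S. Kato, \emph{An exotic Deligne-Langlands correspondence for symplectic groups}, Duke Math. J. \textbf{148} (2009), 305--371.

\bibitem{Kum} S. Kumar, \emph{Homology of certain truncated Lie algebras}, Contemp. Math. \textbf{248} (1999), 309--325.

\bibitem{Kur} K. Kur\c{s}ung\"oz, \emph{Andrews style partition identities}, arXiv preprint, February 2013.

\bibitem{Sa} L. J. Santharoubane, \emph{Cohomology of Heisenberg Lie algebras}, Proc. Amer. Math. Soc. \textbf{87} (1983), 23--28.

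\end{thebibliography}

\end{document}
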